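# The mixed Hodge polynomials of generic character varieties in genus zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the formula conjectured by Hausel, Letellier and Rodriguez-Villegas for the mixed Hodge polynomial of a generic character variety of a punctured sphere, in every rank and for all eigenvalue multiplicities. In every genus we prove their purity conjecture: the pure part of the cohomology is given by the Kac polynomial of the comet-shaped quiver.

## 1. Introduction

Fix $g\ge0$, $k\ge1$ and a $k$-tuple $\mu=(\mu_{ij})$ of partitions of $n$. Let $C_1,\dots,C_k\subset GL_n(\mathbb C)$ be semisimple conjugacy classes with eigenvalue multiplicities $\mu_{ij}$. Assume they are *generic*: the product of all eigenvalues is $1$, and for $0<n'<n$ no product formed from $n'$ eigenvalues of each class is $1$. Put
$$\mathrm{Rep}_\mu=\Big\{(a_l,b_l,X_i)\in GL_n^{2g}\times\prod C_i:\ \prod(a_l,b_l)\prod X_i=1\Big\},\qquad M_\mu=\mathrm{Rep}_\mu/\!/GL_n .$$
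The group $PGL_n$ acts freely, and $M_\mu$ is empty or smooth affine of dimension $D=n^2(2g-2+k)-\sum\mu_{ij}^2+2$ [HLV1].

Let $\tilde H_\nu$ be the modified Macdonald polynomials, and let $a,l$ be the arm and leg lengths of a cell. Define
$$\Omega(z,w)=\sum_\nu\prod_{\text{cells of }\nu}\frac{(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}\prod_{i=1}^k\tilde H_\nu(\mathbf x_i;z^2,w^2),$$
$$\operatorname{Log}\Omega=\sum_\mu\frac{\mathbb H_\mu(z,w)}{(z^2-1)(1-w^2)}\,m_\mu .\tag{1}$$
Here Log is the plethystic logarithm and $m_\mu$ is a product of monomial symmetric functions. The main conjecture of [HLV1, HLV2] says that the cohomology of $M_\mu$ is Hodge–Tate and that
$$\sum_{i,j} h_c^{i,i;j}(M_\mu)\,q^it^j=(t\sqrt q)^{D}\,\mathbb H_\mu\big(-t\sqrt q,\,1/\sqrt q\big).\tag{HLV}$$

### Previous results

The specialization $t=-1$ was proved in [HLV1]. The paper [HLV2] deduced that $M_\mu$ is connected if non-empty. It also proved that $\mathbb H_\mu(0,\sqrt q)$ is the Kac polynomial $A_\mu(q)$ of a comet-shaped quiver. Shu [Shu] has studied connectedness beyond the generic case.

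Mellit proved that $\mathbb H_\mu$ is a polynomial [M1] and that (HLV) holds at $q=1$ [M2]. He also proved the Hodge–Tate property and curious hard Lefschetz [M3]. His survey [M4] lists (HLV) as open.

The pure part of (HLV) is called the purity conjecture. Schiffmann and Vasserot [SV] recently proved it for twisted character varieties, where $k=1$ and $C_1$ is central. They leave the parabolic case open [SV, §1.4]. The preprint [P] addresses the pure part for $g=0$ and indivisible $\mu$.

### New results

**Theorem A.** *For $g=0$, formula (HLV) holds for all $n$, $k$, $\mu$ and all generic classes. In particular, in genus zero $\mathbb H_\mu$ is a polynomial in $z^2,w^2$ with non-negative integer coefficients.*

**Theorem B.** *For all $g$, $n$, $k$, $\mu$ and all generic classes,*
$$\sum_i h_c^{i,i;2i}(M_\mu)\,q^i=q^{D/2}A_\mu(q).$$

The leading coefficient in Theorem B is the connectedness theorem of [HLV2]. For $g\ge1$ we do not prove (HLV) beyond its pure part.

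### Method and credit

In genus zero, $\Omega$ counts parabolic bundles with a nilpotent endomorphism, and $w^2$ records minus the degree. We show that this degree controls the weight filtration of $M_\mu$. On bundles of degree $-d$ with no positive summand, the tautological classes of excess weight are power sums in only $d$ variables. This gives a lower bound for every step of the weight filtration. Mellit's theorems then force equality.

Several tools are adapted from earlier work:

- Jordan strata and their purity [Sc, Da];
- generation by zero sections [SS], with a quiver version in [SV];
- dimensional reduction in the sense of Kontsevich–Soibelman and Davison, here with Laumon's kernel [La];
- weights of tautological classes [She];
- an auxiliary full flag [HLV3, M3].

For $d=0$, our final comparison of total dimensions is the same as the last step of [SV].

## 2. Conventions and quoted results

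Cohomology has rational coefficients. Our stacks are quotient stacks of finite type over $\mathbb C$. Their cohomology, direct images and mixed Hodge structures are defined through Borel approximations. We use two standard facts.

**(S1)** $H^m_c$ has weights $\le m$. For a smooth stack, $H^m$ has weights $\ge m$, and restriction to an open substack is surjective on $W_mH^m$.

**(S2)** Let $Y$ be a smooth $\mathbb G_m$-variety with a proper equivariant map to a vector space with positive weights. Then $H^*(Y)$ equals the cohomology of the central fibre, and hence is pure.

Put
$$\mathbb W_\mu(z,w)=\sum_{j,b}\dim \mathrm{Gr}^W_{j+b}H^j(M_\mu)\,z^{D-j}w^b .$$
By Poincaré duality, (HLV) says $\mathbb W_\mu(z,w)=\mathbb H_\mu(-z,w)$. We quote the following.

- $\mathbb H_\mu$ is a polynomial [M1], and $\mathbb H_\mu(z,w)=\mathbb H_\mu(w,z)=\mathbb H_\mu(-z,-w)$ [HLV2].
- $\mathbb W_\mu(z,1)=\mathbb H_\mu(-z,1)$ [M2].
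- $H^*(M_\mu)$ is Hodge–Tate, and $\mathbb W_\mu(z,w)=\mathbb W_\mu(w,z)$ by curious hard Lefschetz [M3].

Together they give $\mathbb W_\mu(1,w)=\mathbb H_\mu(-1,w)$. For $g=0$, the polynomial $\mathbb H_\mu$ is even in each variable, so $M_\mu$ has no odd cohomology.

Let $\alpha=(\mu,d)$ with $d\ge0$, and suppose $g=0$ or $d=0$. Define
$$\mathsf h_\alpha(q)=\sum_{b\le d}[w^{2b}]\,\mathbb H_\mu(\sqrt q,w),\qquad 
\mathsf w_\alpha(q)=\sum_i\dim W_{2i+2d}H^{2i}(M_\mu)\,q^{D/2-i}.$$
The quoted results give
$$\mathsf h_\alpha(1)=\mathsf w_\alpha(1).\tag{2}$$
Theorems A and B amount to the equality $\mathsf h_\alpha=\mathsf w_\alpha$.

## 3. Nilpotent endomorphisms

Fix flag lengths $\ell_1,\dots,\ell_k$. A *type* of rank $n$ is an array $(\mu_{ij})_{j\le\ell_i}$ of non-negative integers with all row sums $n$. Sorting the rows gives partitions. For each type we fix generic classes, which exist by [HLV1, Lemma 2.1.2].

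Let $\Sigma$ be a smooth projective curve of genus $g$ with distinct points $p_1,\dots,p_k$. Fix a line bundle $L$ of degree $g-1$. A *parabolic bundle* is a vector bundle $E$ with a flag of length $\ell_i$ in each $E_{p_i}$. Repeated steps are allowed. We use two categories.

- **(Σ)** Parabolic bundles with $H^0(E\otimes L)=0$. Put $V_*=H^1(E\otimes L)$, which has dimension $d=-\deg E$.
- **(Q)** Vector spaces $E$ with $k$ flags and $g$ arbitrary endomorphisms $A_1,\dots,A_g$. Put $V_*=0$ and $d=0$.

We write **(P)** for case (Σ) with $g=0$. There the condition says that $E$ is a sum of line bundles $\mathcal O(-a)$ with $a\ge0$.

Let $V_{ij}$ be the graded pieces of the flags, and let $\iota$ range over the indices $ij$ and $*$. The *class* of an object is $\alpha=(\dim V_\iota)=(\mu,d)$. Objects of class $\alpha$ form a smooth stack $B_\alpha$ of dimension $D/2-1$.

Let $\mathcal E_\alpha$ be the stack of pairs $(E,\phi)$, where $\phi$ is an endomorphism of the object $E$. The eigenvalues of $\phi$ on the spaces $V_\iota$ define
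$$\chi:\mathcal E_\alpha\to Z_\alpha=\prod_\iota\operatorname{Sym}^{\alpha_\iota}\mathbb A^1 .$$
Put $\mathcal N_\alpha=\chi^{-1}(0)$ and $N_\alpha=H_c^*(\mathcal N_\alpha)$. We regard $B_\alpha\subset\mathcal N_\alpha$ as the locus $\phi=0$.

### The coproduct

Suppose $\pi:X\to\mathbb A^r$ is a product with fibre $Y$ over a dense Zariski open set. A class in $H_c^m(X_0)$ extends to a section of $R^m\pi_!\mathbb Q$ on a small ball. Restricting it to the open set defines the *cospecialization* map $H_c^*(X_0)\to H_c^*(Y)$. This map commutes with proper pullback, with extension by zero, and with multiplication by classes on $X$.

Given $\alpha=\alpha_1+\dots+\alpha_r$ with non-zero parts, pull $\mathcal E_\alpha$ back along
$$\mathbb A^r\to Z_\alpha,\qquad (a_i)\mapsto\sum\alpha_i[a_i].\tag{3}$$
Where the $a_i$ are distinct, the generalized eigenspace decomposition makes this family a product with fibre $\prod\mathcal N_{\alpha_i}$. We obtain maps
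$$\delta_{\alpha_1,\dots,\alpha_r}:N_\alpha\to N_{\alpha_1}\otimes\dots\otimes N_{\alpha_r},$$
compatible with permutations of the parts.

We can move one eigenvalue away first and then separate the others. By the Künneth formula, each of these maps is therefore an iterate of the maps with $r=2$. So $\mathbb Q\oplus\bigoplus_{\alpha\ne0} N_\alpha$ is a cocommutative, coassociative graded coalgebra.

Let $P_\alpha\subset N_\alpha$ be its primitive part, that is, the common kernel of the maps $\delta$ with $r\ge2$. Define
$$J_\alpha=\Big\{\xi\in H^*(B_\alpha):\ \int_{B_\alpha}\xi\cdot c|_{B_\alpha}=0\ \text{ for all }c\in P_\alpha\Big\}.$$

## 4. Purity and the zero section

In this section we are in case (P) or (Q). Our category then lies in a hereditary abelian category $\mathcal A$ and is closed under subobjects and extensions. In case (P), $\mathcal A$ consists of coherent sheaves on the weighted projective line with weights $\ell_i$ [GL]. In case (Q), it consists of representations of the comet-shaped quiver. Classes of objects can be viewed in $K_0(\mathcal A)$.

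### Jordan strata

Let $\gamma=(\gamma_1,\dots,\gamma_r)$ be non-zero classes with sum $\alpha$. Choose distinct numbers $a_1,\dots,a_r$. Let $\overline X_\gamma$ classify the following data:

- a number $s\in\mathbb A^1$ and a pair $(E,\phi)\in\mathcal E_\alpha$;
- a filtration $0=E_0\subset\dots\subset E_r=E$ in $\mathcal A$, such that $K_i=E_i/E_{i-1}$ has class $\gamma_i$ and $(\phi-sa_i)E_i\subset E_{i-1}$.

By properness of Quot schemes and Grassmannians, $\overline X_\gamma$ is proper over $\mathbb A^1\times\mathcal E_\alpha$. Over $s\neq0$ it is $\mathbb G_m\times\prod B_{\gamma_i}$.

At $s=0$ we have $E_i\subset\ker\phi^i$. Let $S_\gamma$ be the open part of this fibre where all the induced maps $K_{i+1}\to K_i$ are injective. Equivalently, $E_i=\ker\phi^i$ for all $i$.

The non-empty $S_\gamma$ are finite in number and partition $\mathcal N_\alpha$. Write $\gamma'\ge\gamma$ if each difference $[\ker\phi'^{\,i}]-[\ker\phi^i]$ is the class of an object of $\mathcal A$. The image of $\overline X_{\gamma,0}$ in $\mathcal N_\alpha$ is closed and lies in the union of the strata with $\gamma'\ge\gamma$. The preimage of the stratum $\gamma$ is exactly $S_\gamma$.

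Hence there is a filtration by closed substacks
$$B_\alpha=Y_1\subset Y_2\subset\dots\subset\mathcal N_\alpha\tag{4}$$
in which each $Y_m\setminus Y_{m-1}$ is some $S_\gamma$, and the corresponding $\overline X_{\gamma,0}$ maps into $Y_m$.

**Lemma 1.** *The open substack $X_\gamma=S_\gamma\cup\{s\ne0\}$ of $\overline X_\gamma$ is smooth over $\mathbb A^1$, of relative dimension $\sum\dim B_{\gamma_i}$.*

*Proof.* We need only check points of $S_\gamma$. First take a nilpotent matrix $\phi$. Let $\mathfrak p$ and $\mathfrak n$ be the matrices that preserve, respectively lower, its kernel filtration. The centralizer of $\phi$ lies in $\mathfrak p$ and has dimension $\dim\mathfrak p-\dim\mathfrak n$. So $\operatorname{ad}\phi:\mathfrak p\to\mathfrak n$ is onto.

In case (P), relative deformations are governed by the corresponding complex of sheaves $\mathfrak p\to\mathfrak n$. This map is generically surjective. Hence the obstruction space $\operatorname{coker}(H^1(\mathfrak p)\to H^1(\mathfrak n))$ vanishes.

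In case (Q), the obstruction space is a quotient of the cokernel of $\operatorname{ad}\phi$ on the arrow components. That cokernel vanishes by the matrix statement, applied to the sum of the vertex spaces.

In both cases the relative dimension is minus the Euler characteristic of $\bigoplus R\mathrm{Hom}(K_i,K_i)$. ∎

**Lemma 2.** *The ring $H^*(S_\gamma)$ is generated by the Chern classes of the bundles $V_\iota(K_i)$.*

*Proof.* Let $\mathrm{Ch}$ be the stack of chains $K_r\subset\dots\subset K_1$ of classes $\gamma_i$, with $K_1\in B_{\gamma_1}$. Passing to the associated graded object gives $S_\gamma\to\mathrm{Ch}$, and the direct sum gives a section. The Rees family $\sum E_i\tau^i$, with endomorphism $\tau^{-1}\phi$, is an $\mathbb A^1$-homotopy from the identity to the retraction onto this section. So $H^*(S_\gamma)=H^*(\mathrm{Ch})$.

Let $\mathcal U_i$ be an open substack of finite type of the moduli stack of $\mathcal A$, containing all the quotients $K_i/K_{i+1}$. Since $\mathcal A$ is hereditary, $\mathrm{Ch}$ is open in an iterated vector bundle stack over $\prod\mathcal U_i$ (see [GHS, §3]). In particular it is smooth.

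*The cohomology is pure.* In case (Q), $\mathrm{Ch}=[Y/GL_m]$, where $Y$ is smooth and is projective over $\mathfrak{gl}_m^g$. Apply (S2) to the scaling action.

In case (P), sending a chain to the vector bundle underlying $K_1$ is a projective morphism. Only finitely many bundles $F=\bigoplus\mathcal O(-b_j)$ occur. The versal family over $H^1(\operatorname{End}F)$ is a smooth chart of the stack of bundles. The cocharacter of $\operatorname{Aut}F$ with weights $b_j$ acts on this chart with positive weights. By (S2), the projective fibre $Y_F$ of $\mathrm{Ch}$ over $F$ has pure cohomology. As $\operatorname{Aut}F$ is connected, $H_c^*([Y_F/\operatorname{Aut}F])$ is pure. Excision and Poincaré duality show that $H^*(\mathrm{Ch})$ is pure.

*Generators.* By purity and (S1), it suffices to find generators for the lowest weight cohomology of each $\mathcal U_i$. In case (Q), take for $\mathcal U_i$ the stack of all representations of the given dimension. Its cohomology is generated by the Chern classes of the vertex spaces.

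In case (P), take the tilting bundle $T=\bigoplus T_j$ of [GL], whose summands form an exceptional sequence. Twist it so that $\operatorname{Ext}^1(T,K_i)=0$ for all our chains. Let $\mathcal U_i$ consist of the sheaves $Q$ of the required class with $\operatorname{Ext}^1(T,Q)=0$. By tilting theory there is a canonical exact sequence
$$0\to T'\to T''=\bigoplus_j\operatorname{Hom}(T_j,Q)\otimes T_j\to Q\to0 .$$
Here $T'$ is a sum of copies of the $T_j$, with multiplicities determined by the class of $Q$. This identifies $\mathcal U_i$ with an open substack of
$$\Big[\operatorname{Hom}(T',T'')\Big/\operatorname{Aut}T'\times\prod_j GL(\operatorname{Hom}(T_j,Q))\Big].$$
So its lowest weight cohomology is generated by the Chern classes of the multiplicity bundles of $T'$ and $T''$.

Apply $\operatorname{Hom}(T_j,-)$ to the sequence. By unitriangularity, these multiplicity bundles are integer combinations, in K-theory, of the classes $R\mathrm{Hom}(T_j,K_i)-R\mathrm{Hom}(T_j,K_{i+1})$.

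Finally, $K_0(\mathcal A)$ is generated by the pullback of $\mathcal O_{\mathbb P^1}(1)$ and the simple sheaves at the marked points. Up to shift, $R\mathrm{Hom}$ from these objects gives $V_*$ and the $V_{ij}$. ∎

By (4) and Lemma 2, $N_\alpha$ lives in even degrees and $N_\alpha^{2j}$ has Hodge type $(j,j)$. By Katz's theorem [HV, Appendix], its graded dimension $[N_\alpha]=\sum\dim N_\alpha^{2j}q^j$ can be read from the point count of $\mathcal N_\alpha$, expanded in $q^{-1}$. These counts are known:
$$\sum_\alpha[N_\alpha]\,\mathbf x^\mu t^d=\begin{cases}\Omega(\sqrt q,\sqrt t)&\text{in case (P)},\\ \Omega(\sqrt q,0)&\text{in case (Q)}.\end{cases}\tag{5}$$
Here $\mathbf x_i$ consists of $\ell_i$ variables. The first line is Mellit's count of non-positive parabolic bundles with a nilpotent endomorphism on $\mathbb P^1$ [M2, §§5 and 7].

For the second line, sum over the Jordan types $\nu$ of $\phi$. The commuting $g$-tuples, divided by the order of the centralizer, contribute the hook factor of $\Omega(0,\sqrt q)$. The stable flags contribute $\prod\tilde H_\nu(\mathbf x_i;0,q)$ [HLV2, §2]. Now use $\Omega(z,w)=\Omega(w,z)$.

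**Proposition 3.** *In cases (P) and (Q), restriction $P_\alpha\to H_c^*(B_\alpha)$ is injective. Thus the graded dual of $P_\alpha$ is $H^*(B_\alpha)/J_\alpha$.*

*Proof.* Let $c\in P_\alpha$ vanish on $Y_{m-1}$, where $m\ge2$. Then $c|_{Y_m}$ is the extension by zero of a class $c'\in H_c^*(S_\gamma)$, and $\gamma$ has $r\ge2$ parts. The pullback of $c$ to $\overline X_{\gamma,0}$ is also the extension by zero of $c'$.

We have $\delta_{\gamma_1,\dots,\gamma_r}(c)=0$. Use functoriality for the proper map from $\overline X_\gamma$ and for the open inclusion $X_\gamma\subset\overline X_\gamma$, which is an isomorphism over $s\ne0$. It follows that $c'$ cospecializes to zero in the family $X_\gamma$.

By Lemma 1, integration along the fibres of $X_\gamma$ is a morphism from a direct image sheaf to the constant sheaf on $\mathbb A^1$. Hence $\int_{S_\gamma}\xi c'=0$ for every $\xi\in H^*(X_\gamma)$.

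The bundles $V_\iota(K_i)$ are defined on all of $X_\gamma$. So $H^*(X_\gamma)\to H^*(S_\gamma)$ is onto by Lemma 2, and Poincaré duality gives $c'=0$. Induction on $m$ finishes the proof. ∎

## 5. Primitive classes and connections

In this section we are in case (Σ), of any genus, or in case (Q). Add a full flag with index $0$, placed at a new point $p_0$ in case (Σ). Write $\tilde\mu$ and $\tilde\alpha$ for the enlarged type and class. Section 3 applies to these objects.

An array $\lambda=(\lambda_{ij})_{0\le i\le k}$ of complex numbers is *generic of degree* $d\in\mathbb Z$ if

- $\sum\lambda_{ij}\tilde\mu_{ij}=d$, and
- $\sum\lambda_{ij}\nu_{ij}\notin\mathbb Z$ for every type $\nu\le\tilde\mu$ of rank strictly between $0$ and $n$.

No such $\nu$ is proportional to $\tilde\mu$, because of the full flag. So a very general array of degree $d$ is generic. For a class $\beta$, put $\lambda(\beta)=\beta_*-\sum\lambda_{ij}\beta_{ij}$.

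A *$\lambda$-connection* on a parabolic bundle is a logarithmic connection whose residues preserve the flags and act on $V_{ij}$ by $\lambda_{ij}$. In case (Σ), let $U_\lambda\to B_{\tilde\alpha}$ classify $\lambda$-connections.

In case (Q), let $U_\lambda\to B_{\tilde\alpha}$ classify endomorphisms $A_l^*$ and $\rho_i$ of $E$ with
$$\sum_l[A_l,A_l^*]+\sum_i\rho_i=0,$$
where $\rho_i$ preserves the $i$-th flag and acts on $V_{ij}$ by $\lambda_{ij}$.

For generic $\lambda$, all points of $U_\lambda$ are irreducible objects. This follows from the residue theorem in case (Σ), and by taking traces in case (Q).

**Proposition 4.** *Let $\lambda$ be generic of degree $d$, and let $\xi\in W_{2i}H^{2i}(B_{\tilde\alpha})$. Then $\xi$ vanishes on $U_\lambda$ if and only if $\xi\in J_{\tilde\alpha}$.*

*Proof.* We drop the subscripts $\tilde\alpha$ and $\lambda$.

*Step 1: $U$ as a zero locus.* We construct an affine bundle $\mathcal V$ and a vector bundle $\mathcal W$ over $B$, with a fibrewise affine map $\mathsf m:\mathcal V\to\mathcal W$ such that $U=\mathsf m^{-1}(0)$.

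In case (Σ), $\mathcal V$ consists of $\lambda$-connections with an additional pole of bounded, sufficiently large order at an auxiliary point $x$. The map $\mathsf m$ takes the polar part at $x$. In case (Q), $\mathcal V$ consists of all $(A_l^*,\rho_i)$, and $\mathsf m=-\sum[A_l,A_l^*]-\sum\rho_i$.

By Serre duality or the trace pairing, the covectors that kill the linear part of $\mathsf m$ form $\mathcal E\subset\mathcal W^*$. For $\phi\in\mathcal E$, the number $f(\phi)=\langle\mathsf m(v),\phi\rangle$ does not depend on $v$. If the generalized eigenobjects of $\phi$ have classes $\alpha_i$ and eigenvalues $a_i$, then
$$f(\phi)=\sum a_i\lambda(\alpha_i).\tag{6}$$

This is immediate in case (Q). In case (Σ) it is the classical obstruction calculation (compare [CB]), which we recall. Choose a $\phi$-stable full flag of subbundles. Split it over the affine curve $\Sigma\setminus x$, compatibly with the parabolic structure. Take a direct sum of $\lambda$-connections on the resulting line bundles. By the residue theorem, $f$ can be computed with any pole order at $x$. In a frame at $x$ adapted to the flag, both $\phi$ and the connection are triangular. The residue theorem on each line bundle now gives (6).

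In particular $f(\mathrm{id})=0$, so $\mathsf m$ takes values in $\mathcal W_0=\mathrm{id}^\perp$. At a point of $U$, a covector killing the full differential of $\mathsf m$ is an endomorphism of that irreducible object. It is therefore scalar. So $\mathsf m$ is transverse to the zero section of $\mathcal W_0$.

We identify $\mathcal E/\text{scalars}\subset\mathcal W_0^*$ with the traceless part $\mathcal E^0$ of $\mathcal E$.

*Step 2: dimensional reduction.* Let $\Psi=Rj_*\mathbb Q$, where $j:\mathbb A^1\setminus\{1\}\to\mathbb A^1$. Its stalk at $0$ is $\mathbb Q$, and $R\Gamma_c(\mathbb A^1,\Psi)=0$. Therefore
$$R\Gamma_c(\mathbb A^m,h^*\Psi)=0\quad\text{for every non-constant affine function }h.\tag{7}$$
On $\mathcal T=\mathcal V\times_B\mathcal W_0^*$ put $F(v,\eta)=\langle\mathsf m(v),\eta\rangle$. Consider restriction to $\eta=0$:
$$H_c^*(\mathcal T,F^*\Psi)\to H_c^*(\mathcal V)\cong H_c^{*-2\operatorname{rk}\mathcal V}(B).\tag{8}$$
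We compute its image in two ways.

First integrate over $v$. By (7), the map (8) becomes, up to a common shift, the restriction $H_c^*(\mathcal E^0,f^*\Psi)\to H_c^*(B)$.

Next integrate over $\eta$. By (7), the map (8) is induced by a morphism $\mathbb Q_U[-2e]\to\mathbb Q_{\mathcal V}$, where $e=\operatorname{rk}\mathcal W_0$. Such a morphism is a locally constant multiple of the Thom class of $U$. The multiple is nowhere zero. Indeed, by transversality the situation is locally pulled back from the model $\mathcal V=\mathbb A^e$, $F=\langle v,\eta\rangle$. In that model, (8) is an isomorphism by integration over $v$.

So the image of (8) is the image of the Gysin map of $U\to B$. By Poincaré duality, $\xi|_U=0$ if and only if $\xi$ annihilates the image of $H_c^*(\mathcal E^0,f^*\Psi)$ in $H_c^*(B)$.

*Step 3: the image in $N$.* The image $Z^0$ of $\mathcal E^0$ under $\chi$ is stratified by the decompositions $\tilde\alpha=\alpha_1+\dots+\alpha_r$. Because of the full flag, each map (3) is a closed embedding. The corresponding stratum is
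$$\Big\{(a_i):\ a_i\text{ distinct},\ \sum\operatorname{rk}(\alpha_i)\,a_i=0\Big\},$$
which is the complement of a hyperplane arrangement.

The function (6) is non-zero on every positive-dimensional flat of this arrangement. Otherwise the blocks $\beta$ of that flat would satisfy $\lambda(\beta)=c\operatorname{rk}\beta$ for a constant $c$. Summing gives $c=0$, which contradicts genericity. By (7) and excision, the compactly supported cohomology of each stratum with coefficients in $f^*\Psi$ is therefore of weight $0$ in every degree.

The sheaf $\mathcal H^m=R^m\chi_!\mathbb Q$ is constant on each stratum, with fibre of weights $\le m$. Consider the spectral sequence of mixed Hodge structures [Sa, Remark 4.6]
$$E_2^{p,m}=H^p_c(Z^0,\mathcal H^m\otimes f^*\Psi)\ \Rightarrow\ H_c^{p+m}(\mathcal E^0,f^*\Psi).$$
The term $E_2^{p,m}$ has weights $\le m$. Every differential lowers $m$, so $\mathrm{Gr}^W_mE_2^{0,m}$ survives.

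The complex $\Psi$ lies in degrees $\ge0$, and its zeroth cohomology sheaf is $\mathbb Q$. Hence $E_2^{0,m}=\Gamma_c(Z^0,\mathcal H^m)$. All strata other than the origin are connected and unbounded. So this space consists of the sections supported at the origin, and it equals $P^m$.

Thus the image of $H_c^m(\mathcal E^0,f^*\Psi)\to N^m$ lies in $P^m$ and surjects onto $\mathrm{Gr}^W_mP^m$. Pairing with the lowest weight class $\xi$ factors through $\mathrm{Gr}^W_m$. Together with Step 2, this proves the proposition. ∎

## 6. Tautological classes

Let $R=\mathbb Q[\kappa_{\iota,m}:m\ge1]$, with $\kappa_{\iota,m}$ in degree $2m$. On a family of parabolic bundles we evaluate
$$\kappa_{ij,m}=\operatorname{ch}_m(V_{ij}),\qquad\kappa_{*,m}=-\int_\Sigma\operatorname{ch}_{m+1}(E).$$
In case (Q) we use only the $\kappa_{ij,m}$. Let $R_{\le d}$ be the span of the monomials with at most $d$ factors of the form $\kappa_{*,m}$. Put $u=\sum_j\kappa_{1j,1}$.

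The next observation is what links degree to weight.

**Lemma 5.** *In cases (P) and (Q), the map $R_{\le d}\to H^*(B_{(\mu,d)})$ is onto.*

*Proof.* By Lemma 2 with $r=1$, the Chern classes of the $V_\iota$ generate the target. By Grothendieck–Riemann–Roch, $\kappa_{*,m}=\operatorname{ch}_m(V_*)$, and $V_*$ is a vector bundle of rank $d$. Symmetric polynomials in $d$ variables are spanned by products of at most $d$ power sums. ∎

Choose exponents $\lambda^\mu=(\lambda_{ij})_{i\ge1}$ such that $\exp(-2\pi\sqrt{-1}\lambda_{ij})$ are the eigenvalues of $C_i$. Put $d_0=\sum\lambda_{ij}\mu_{ij}\in\mathbb Z$. On the stack $\mathcal M=[\mathrm{Rep}_\mu/GL_n]$, take the Deligne extension of the universal local system with these exponents. It is an analytic family of parabolic bundles, so it defines
$$\theta:R\to H^*(\mathcal M)=H^*(M_\mu)[u].$$
The last equality is the Leray–Hirsch theorem.

**Lemma 6.** *If $g=0$ or $d=0$, then $\theta(R_{\le d})=G_d[u]$ for a graded subspace $G_d\subset H^*(M_\mu)$ with $G_d^{2i}\subset W_{2i+2d}H^{2i}(M_\mu)$.*

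*Proof.* The $V_{ij}$ are the eigenbundles of the $X_i$. They are algebraic, so $\theta(\kappa_{ij,m})\in W_{2m}$. For $g=0$ we claim that
$$\theta(\kappa_{*,m})\in W_{2m+2}H^{2m}(\mathcal M).\tag{9}$$

Let $e_{ij}$ be the spectral projectors of $X_i$. Sweep out the sphere by based loops that cross the punctures one at a time. This presents the Deligne extension topologically by a clutching loop, namely the concatenation of the paths
$$s\mapsto X_1\cdots X_{i-1}\sum_j\exp(-2\pi\sqrt{-1}\,s\lambda_{ij})\,e_{ij},\qquad 0\le s\le1.$$

Form a variety $Y$ from the tori $(\mathbb C^*)^{\ell_i}$ by cyclically gluing the eigenvalue point of the $i$-th torus to the identity of the next. The formulas $X_1\cdots X_{i-1}\sum_jz_je_{ij}$ define an algebraic automorphism of the standard rank $n$ bundle on $\mathcal M\times Y$.

Let $Y'$ be $\mathbb A^1$ with $0$ and $1$ identified. Gluing by this automorphism gives an algebraic vector bundle on $\mathcal M\times Y\times Y'$. Its class $\operatorname{ch}_{m+1}$ lies in $W_{2m+2}$. By the clutching description, the slant product of this class with the evident torus $S^1\times S^1\to Y\times Y'$ is $\pm\theta(\kappa_{*,m})$. Since $H^*(Y\times Y')$ has non-negative weights, (9) follows.

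Now define classes $\kappa'_{\iota,m}$ by multiplying every Chern character by $\exp(-u/n)$. Scalars act with weight one on $E$ and on the $V_{ij}$, so these normalized classes come from $M_\mu$. They obey the same weight bounds. The change from $\kappa$ to $\kappa'$ is triangular and affine over $\mathbb Q[u]$. So we can take for $G_d$ the span of the monomials in the $\kappa'$ with at most $d$ starred factors. ∎

Fix $\alpha=(\mu,d)$. Let $\sigma$ be the automorphism of $R$ that fixes the $\kappa_{ij,m}$ and satisfies
$$\sigma(\kappa_{*,m})=\kappa_{*,m}-\frac{d-d_0}{n}\sum_j\kappa_{1j,m}.$$
It preserves the grading and $R_{\le d}$, and it fixes $u$.

**Proposition 7.** *In cases (P) and (Q), if $\xi\in R_{\le d}$ and $\theta(\xi)=0$, then $\sigma(\xi)$ maps into $J_\alpha$.*

*Proof.* Let $y_j=c_1(V_{0j})$, $\tilde R=R[y_1,\dots,y_n]$ and $\Delta=\prod_{i<j}(y_i-y_j)$. In Steps 1 and 2 we work on the genus $g$ curve $\Sigma$, also when treating case (Q).

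*Step 1: changing exponents.* For generic $\lambda$, let $\mathcal D_\lambda$ be the stack of all parabolic bundles of type $\tilde\mu$ with a $\lambda$-connection. Let $I_\lambda$ be the kernel of $\tilde R\to H^*(\mathcal D_\lambda)$. For $v\in\mathbb Q^n$, let $\tau_v$ be the automorphism of $\tilde R$ given by
$$\kappa_{*,m}\mapsto\kappa_{*,m}+\sum_jv_jy_j^m/m!$$
and fixing the other generators. Write $\lambda+v$ for the array obtained by adding $v_j$ to $\lambda_{0j}$.

Suppose $v\in\mathbb Z^n$, and that either $v$ is constant or the $\lambda_{0j}$ are distinct modulo $\mathbb Z$. Changing the lattice at $p_0$ then gives an isomorphism $\mathcal D_\lambda\cong\mathcal D_{\lambda+v}$. Raising $\lambda_{0j}$ by one replaces $E$ by a subsheaf with quotient $V_{0j}$. Hence
$$I_{\lambda+v}=\tau_{-v}I_\lambda .\tag{10}$$

The connections are irreducible. So for each proper Harder–Narasimhan subbundle $E'$, the induced map $E'\to(E/E')\otimes\omega_\Sigma(\sum p_i)$ is non-zero. This bounds the gaps between the slopes. Consequently $\mathcal D_{\lambda+v}=U_{\lambda+v}$ for large constant $v$. By Proposition 4 and (10), $I_\lambda$ depends only on the degree $e$ of $\lambda$. Call it $I_e$.

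Taking $\lambda$ very general in (10) gives $\tau_{-v}I_{d_0}\subset I_d$ for all $v\in\mathbb Z^n$ with $\sum v_j=d-d_0$. For each element of $I_{d_0}$ this is a polynomial condition on $v$. The integer points are Zariski dense in the hyperplane. So the inclusion also holds for $v=\frac{d-d_0}{n}(1,\dots,1)$.

For this $v$, the maps $\tau_{-v}$ and $\sigma$ agree after evaluation, because $\operatorname{ch}(E_{p_0})=\operatorname{ch}(E_{p_1})$.

*Step 2: $\Delta\sigma(\xi)\in I_d$.* Extend $\lambda^\mu$ by $\lambda_{0j}=0$. The resulting array is generic of degree $d_0$. On $\mathcal D_\lambda$, the residue at $p_0$ is a section of the bundle of endomorphisms that strictly lower the flag. This bundle has Euler class $\pm\Delta$.

On the zero locus of the section, the connection has no pole at $p_0$ and is the Deligne extension of its monodromy. So $\xi$ restricts there to the pullback of $\theta(\xi)=0$. The Euler class is supported on this locus, and therefore $\Delta\xi\in I_{d_0}$. Step 1 gives $\Delta\sigma(\xi)\in I_d$.

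*Step 3: $\Delta\sigma(\xi)$ vanishes on $U_\lambda$ for some generic $\lambda$ of degree $d$.* In case (P) this is clear, since $U_\lambda\subset\mathcal D_\lambda$.

In case (Q) we have $d=0$ and $\sigma(\xi)=\xi$. Choose $\lambda$ generic of degree $0$ with distinct entries. Let $O_i\subset\mathfrak{gl}_n$ be the corresponding semisimple orbits. The class $\Delta\xi$ is defined equivariantly on $\mathfrak{gl}_n^{2g}\times\prod O_i$, through the eigenbundles of the $\rho_i$. On bounded subsets, and for small $\epsilon$, put
$$\Phi_\epsilon=\epsilon^{-2}\log\Big(\prod_l(e^{\epsilon A_l},e^{\epsilon A_l^*})\prod_ie^{\epsilon^2\rho_i}\Big)\in\mathfrak{sl}_n .$$
This extends holomorphically to $\Phi_0=\sum[A_l,A_l^*]+\sum\rho_i$. The map $\Phi_0$ is a submersion along its zero fibre, and $U_\lambda=[\Phi_0^{-1}(0)/GL_n]$.

Take $\epsilon^2=-2\pi\sqrt{-1}\,s$ with $s>0$ small. Then $s\lambda$ is generic, and its entries are distinct modulo $\mathbb Z$. The Riemann–Hilbert correspondence identifies $\mathcal D_{s\lambda}$ analytically with the character stack for the eigenvalues $e^{\epsilon^2\lambda_{ij}}$. By Step 2, $\Delta\xi$ vanishes on that stack, and hence on $\Phi_\epsilon^{-1}(0)$.

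By the implicit function theorem, any compact $U(n)$-stable subset of $\Phi_0^{-1}(0)$ can be deformed equivariantly into $\Phi_\epsilon^{-1}(0)$ for small $\epsilon$. Every equivariant homology class is carried by such a subset. So $\Delta\xi$ vanishes on $U_\lambda$.

*Step 4: forgetting the flag.* By Proposition 4, $\Delta\sigma(\xi)\in J_{\tilde\alpha}$. The map $\pi:\mathcal E_{\tilde\alpha}\to\mathcal E_\alpha$ is proper, and so are the induced maps between the families obtained from (3). Pullback therefore commutes with cospecialization, which gives $\pi^*P_\alpha\subset P_{\tilde\alpha}$.

On the zero sections, $\pi$ is a full flag bundle. So for $c\in P_\alpha$,
$$0=\int_{B_{\tilde\alpha}}\Delta\,\sigma(\xi)\,\pi^*c=\pm\, n!\int_{B_\alpha}\sigma(\xi)\,c .$$
Thus $\sigma(\xi)\in J_\alpha$. ∎

## 7. Proof of Theorems A and B

Use case (P) for Theorem A and case (Q) for Theorem B.

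The graded dual of the coalgebra of §3 is a commutative algebra
$$\mathfrak A=\mathbb Q\oplus\bigoplus_{\alpha\ne0}N_\alpha^\vee .$$
By Proposition 3, its indecomposables of class $\alpha$ are $H^*(B_\alpha)/J_\alpha$. The class $u$ is additive under direct sums, so it acts on $\mathfrak A$ as a derivation. We give the dual of $N_\alpha^{2j}$ the degree $q^j$. Then $H^{2i}(B_\alpha)$ has degree $q^{D/2-1-i}$, and $u$ has degree $q^{-1}$.

For $\alpha=(\mu,d)$ put $\Theta_\alpha=\theta(R_{\le d})=G_d[u]$, graded in the same way. By Lemma 6 its graded dimension is $\mathsf g_\alpha/(q-1)$, where
$$\mathsf g_\alpha(q)=\sum_i\dim G_d^{2i}\,q^{D/2-i}\ \le\ \mathsf w_\alpha(q).\tag{11}$$
All inequalities here are coefficientwise.

By Proposition 7 and Lemma 5, the rule $\theta(\xi)\mapsto\sigma(\xi)$ defines a $\mathbb Q[u]$-linear surjection
$$\Theta_\alpha\twoheadrightarrow H^*(B_\alpha)/J_\alpha .$$
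Filter $\mathfrak A$ by the powers of its augmentation ideal. We obtain a surjection
$$\operatorname{Sym}\Big(\bigoplus_\alpha\Theta_\alpha\Big)\twoheadrightarrow\operatorname{gr}\mathfrak A .\tag{12}$$
It is $\mathbb Q[u]$-linear when $u$ acts on the source as a derivation.

Each $\Theta_\alpha$ is free over $\mathbb Q[u]$. So the source of (12) is free over $\mathbb Q[u]$ in every non-zero class $\alpha$. Hence the kernel $\mathcal K_\alpha$ in that class is also free, and
$$(q-1)[\mathcal K_\alpha]\ge0.\tag{13}$$

The graded dimensions of the source and target of (12) are, respectively,
$$\operatorname{Exp}\Big(\sum_\alpha\frac{\mathsf g_\alpha}{q-1}\,\mathbf x^\mu t^d\Big)\qquad\text{and}\qquad\operatorname{Exp}\Big(\sum_\alpha\frac{\mathsf h_\alpha}{q-1}\,\mathbf x^\mu t^d\Big).$$
The second formula follows from (1) and (5).

We now prove $\mathsf h_\alpha=\mathsf g_\alpha=\mathsf w_\alpha$ by induction on the rank. Suppose this holds for all classes of smaller rank than $\alpha$. In the coefficients of class $\alpha$ in the two exponentials, all terms coming from smaller ranks then agree. Therefore
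$$(q-1)[\mathcal K_\alpha]=\mathsf g_\alpha-\mathsf h_\alpha .$$
By (13) and (11),
$$\mathsf h_\alpha\le\mathsf g_\alpha\le\mathsf w_\alpha .$$
By (2), the outer polynomials have the same value at $q=1$. So all three are equal, which completes the induction.

For $g=0$ the equality $\mathsf h_\alpha=\mathsf w_\alpha$ holds for every $d$. Taking differences in $d$ gives $\mathbb W_\mu(z,w)=\mathbb H_\mu(z,w)=\mathbb H_\mu(-z,w)$. This is Theorem A.

For arbitrary $g$ and $d=0$ it gives
$$\sum_i\dim W_{2i}H^{2i}(M_\mu)\,q^{D/2-i}=\mathbb H_\mu(0,\sqrt q)=A_\mu(q),$$
where the last equality is from [HLV2]. Poincaré duality turns this into Theorem B. ∎

The equality $\mathsf g_\alpha=\mathsf w_\alpha$ also identifies the weight filtration. In genus zero, $W_{2i+2d}H^{2i}(M_\mu)$ is spanned by the degree $2i$ monomials in the normalized tautological classes with at most $d$ starred factors.
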